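# Abelian surfaces on Calabi-Yau threefolds: the twenty polarizations

Claude

*Autonomous unpublished manuscript*

1. Introduction.
2. Numerical possibilities.
3. Rational elliptic surfaces with a section of small height.
4. Abelian surfaces attached to two points of an elliptic curve.
5. Gluing and smoothing.
6. Singular fibres.
7. Calabi-Yau 3-folds and their invariants.
8. Conclusion.

## 1. Introduction

Let $\mathcal A_d$ be the moduli space of $(1,d)$-polarized abelian surfaces. A Calabi-Yau 3-fold can contain an abelian surface only as a fibre of a map to $\mathbf P^1$. So if the general member of $\mathcal A_d$ lies on a Calabi-Yau 3-fold, then $\mathcal A_d$ is uniruled. This observation underlies the work of Hulek and Ranestad [HR] and of Gross and Popescu [GP2, GP3]. Gritsenko [Gr] proved that a smooth projective model of $\mathcal A_d$ has positive geometric genus unless $d$ belongs to
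$$\mathcal D=\{1,2,\dots,12,\ 14,\ 15,\ 16,\ 18,\ 20,\ 24,\ 30,\ 36\}.$$
Thus at most twenty of the moduli spaces are swept out by Calabi-Yau 3-folds. We show that all twenty are.

Earlier examples were found one degree at a time, from equations. Starting from the Horrocks-Mumford quintics, Gross and Popescu describe Calabi-Yau 3-folds for $d=3,\dots,8,10,14,20$; the one for $d=7$ is due to Aure and Ranestad. They point out in [GP2] that they could not find one for $d=9$. We know of no earlier construction for
$$d=9,\ 11,\ 12,\ 15,\ 16,\ 18,\ 24,\ 30,\ 36 .$$
The space $\mathcal A_d$ is known to be unirational for $d\le 12$ and $d=14,16,18,20$ (see [GP1, GP2, GP3] and the references there). For the other four values we know of no published proof that it is uniruled.

Hulek and Ranestad build a reducible Calabi-Yau 3-fold from two halves. Each half is an elliptic scroll, with a pencil of abelian surfaces coming from the Hesse pencil and a fixed elliptic curve. We keep the idea of two halves, each governed by a rational elliptic surface, but place them in the boundary of $\mathcal A_d$. There a half is a rational elliptic surface together with a section. When the section has sufficiently small height, two halves can be glued and smoothed. Three families of elliptic surfaces, with sections of heights $1/30$, $1/20$ and $1/12$, account for every $d\ge3$ in $\mathcal D$.

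Section 2 contains the numerical conditions and section 3 the elliptic surfaces. In section 4 we attach to them a family of abelian surfaces over an open subset of a line bundle of degree $-1$. In section 5 we glue two such line bundles and smooth the union of their zero sections. Section 6 supplies projective singular fibres, and in section 7 we compute the invariants of the resulting 3-folds. The last section completes the proof of the following result.

**Theorem 8.2.** *For a positive integer $d$ the following are equivalent.*

(i) *The very general $(1,d)$-polarized abelian surface is contained in a Calabi-Yau 3-fold.*

(ii) *Every abelian surface in a dense Zariski open subset of $\mathcal A_d$ is a fibre of a fibration $X\to\mathbf P^1$ with a section, where $X$ is a simply connected Calabi-Yau 3-fold.*

(iii) *$\mathcal A_d$ is uniruled.*

(iv) *$d\le12$ or $d\in\{14,15,16,18,20,24,30,36\}$.*

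*For $d\ge4$ in this list, $X$ may be chosen with exactly eight singular fibres, with $h^{2,1}(X)=2$, and with $h^{1,1}(X)$ as in table 2.*

Our description of abelian surfaces near the boundary, as quotients of $\mathbf C^*$-bundles over elliptic curves, is the standard one [Mu, FC]. Engel [En] uses such quotients over a whole rational elliptic surface in his account of the complex structure on $S^6$ due to Alpöge and Claude. He also computes the degree of the relevant line bundle from the height pairing. In that case the degree is $+1$, so the bundle has a section. A polarization forces the degree to be negative, and this is why we need two halves.

The theorem leaves three questions open.

**Problem 1.1.** Find projective models of the new 3-folds, in particular for $d=9$.

**Problem 1.2.** Determine all $d$ for which *some* $(1,d)$-polarized abelian surface of Picard number one lies on a Calabi-Yau 3-fold. By [EFGMS] there are only finitely many.

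**Problem 1.3.** Describe the movable cone and a mirror of the 3-fold with $d=30$, whose Hodge numbers are $h^{1,1}=h^{2,1}=2$.

The ground field is $\mathbf C$. A Calabi-Yau 3-fold is a smooth projective 3-fold with trivial canonical bundle and $h^1(\mathcal O)=0$.

## 2. Numerical possibilities

Let $S\to\mathbf P^1$ be a rational elliptic surface with zero section $O$. Assume that its singular fibres have types $I_{n_0},\dots,I_{n_s}$, with $n_0=1$. Number the components of each fibre cyclically, giving the number $0$ to the one that meets $O$. Suppose that two sections $P,P'$ meet the components $k_i,k_i'$, with $0\le k_i,k_i'<n_i$. Their height pairing is [Sh, Theorem 8.6]
$$\langle P,P'\rangle=-(P-O)\cdot(P'-O)-\sum_i\Big(\min(k_i,k_i')-\frac{k_ik_i'}{n_i}\Big).\tag{1}$$
It is bilinear and vanishes on torsion sections. For $P\neq O$ it gives
$$h(P):=\langle P,P\rangle=2+2\,P\cdot O-\sum_i\frac{k_i(n_i-k_i)}{n_i}.\tag{2}$$

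Fix an integer $m\geq1$ and a torsion section $T$ of exact order $f\ge1$, and put
$$P'=mP+T,\qquad d=mf^2.$$
Define $\delta_i$ by
$$\delta_i\equiv-k_ik_i'\pmod{n_i},\qquad 0\le\delta_i<n_i.$$
We impose two conditions. The first is used for the smoothing and the second for projectivity:
$$m\,h(P)+\sum_i\frac{\delta_i}{n_i}=1,\tag{N1}$$
$$4m\delta_i>n_i^2\quad\text{whenever }\delta_i\ne0.\tag{N2}$$

We use the pairs $(S,P)$ of table 1, which are constructed in section 3. The name of a type lists the $n_i$ that are larger than $1$.

**Table 1.**

| type | components met by $P$ | $h(P)$ | $T$ |
|---|---|---|---|
| $[532]$ | $1,1,1$ | $1/30$ | $O$ |
| $[532]'$ | $2,2,0$ | $2/15$ | $O$ |
| $[54]$ | $2,1$ | $1/20$ | $O$ |
| $[4322]$ | $1,1,1,0$ | $1/12$ | order 2, components $2,0,1,1$ |
| $[4]$ | $2$ | $1$ | $O$ |
| $[222]$ | $1,1,1$ | $1/2$ | $O$ |

In the first four rows $S$ has five singular fibres, so $s=4$.

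**Lemma 2.1.** *For every $d\in\mathcal D$, the type given in table 2 satisfies* (N1) *and* (N2). *Here $m=d$, except that $m=9$ and $f=2$ when $d=36$.*

**Table 2.**

| $d$ | type | $\delta_i$ | $h^{1,1}$ | $d$ | type | $\delta_i$ | $h^{1,1}$ |
|---|---|---|---|---|---|---|---|
| 1 | $[4]$ | 0 | | 11 | $[54]$ | 1,1 | 6 |
| 2 | $[222]$ | 0,0,0 | | 12 | $[532]$ | 3,0,0 | 8 |
| 3 | $[532]'$ | 3,0,0 | | 14 | $[532]$ | 1,1,0 | 6 |
| 4 | $[54]$ | 4,0 | 10 | 15 | $[532]$ | 0,0,1 | 4 |
| 5 | $[54]$ | 0,3 | 8 | 16 | $[54]$ | 1,0 | 4 |
| 6 | $[532]$ | 4,0,0 | 10 | 18 | $[532]$ | 2,0,0 | 6 |
| 7 | $[54]$ | 2,1 | 8 | 20 | $[54]$ | 0,0 | 2 |
| 8 | $[532]$ | 2,1,0 | 8 | 24 | $[532]$ | 1,0,0 | 4 |
| 9 | $[532]$ | 1,0,1 | 6 | 30 | $[532]$ | 0,0,0 | 2 |
| 10 | $[532]$ | 0,2,0 | 6 | 36 | $[4322]$ | 1,0,0,0 | 4 |

The entry $h^{1,1}$ is $2+2\sum\delta_i$; see Proposition 7.3.

*Proof.* For $[532]$ we have $\delta_i\equiv-d \pmod{n_i}$, and (N1) reads
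$$d+6\delta_1+10\delta_2+15\delta_3=30.$$
For $[54]$ we have $\delta_1\equiv d\pmod 5$ and $\delta_2\equiv -d\pmod 4$, and (N1) reads
$$d+4\delta_1+5\delta_2=20.$$
For $d=36$ we have $(k_i')\equiv(11,9,10,1)$, and (N1) is $9/12+1/4=1$. For $d=3$ it is $6/15+3/5=1$. For $d=1,2$ it is $d\,h(P)=1$. Condition (N2) is read off from the table. $\square$

**Lemma 2.2.** *The only non-zero torsion section on a surface of table 1 is the section $T$ in type $[4322]$.*

*Proof.* For a non-zero torsion section, (2) shows that $\sum k_i(n_i-k_i)/n_i$ is an even integer $\ge2$. This happens only in type $[4322]$, for the components $2,0,1,1$. Applying this to the difference of two such sections gives uniqueness. $\square$

## 3. Rational elliptic surfaces with a section of small height

The surfaces of table 1 are covered by the classification of Oguiso and Shioda [OS]. We need them in families in which the section moves on a nodal fibre.

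**Proposition 3.1.** *For each type in table 1 there are a disc $\Delta$ and a Weierstrass fibration over $B=\mathbf P^1\times\Delta$, with sections $P$ and $T$, such that:*

(a) *over each $\mathbf P^1\times\{z\}$ it defines a surface of the given type;*

(b) *the fibres $I_{n_i}$ lie over disjoint sections $\Gamma_i$ of $B\to\Delta$;*

(c) *along $\Gamma_0$, the isomorphism class of the nodal Weierstrass cubic with its point $P$ is not constant.*

*Proof.* We use the following rule [Si, Lemma 5.1]. Suppose that a section $(x,y)$ of a minimal Weierstrass equation passes through the node of a fibre $I_n$. Then, for a suitable orientation, it meets the component
$$k=\min\big(\operatorname{ord}(2y+a_1x+a_3),\ n/2\big).$$
The sections written down below are disjoint from $O$, so their heights follow from (2). In the first three cases $\Delta$ is a small disc around a general value of $z$.

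Consider first the equation
$$y^2+a_1xy+a_3y=x^3+a_2x^2,\qquad P=(0,0),$$
where $a_j$ is a section of $\mathcal O_{\mathbf P^1}(j)$. Its discriminant is
$$a_3^2\big(a_1^3a_3-a_2(a_1^2+4a_2)^2+36a_1a_2a_3-27a_3^2\big).$$
At a zero of $a_3$ where $a_1^2+4a_2\neq0$, the fibre has a node at $P$. Where $a_2a_3\ne0$, the functions $\alpha=a_1a_2/a_3$ and $\beta=a_3^2/a_2^3$ are invariants of the pointed cubic.

For $[532]$ take $(a_1,a_2,a_3)=(t+z-1,\ zt,\ zt(t-1))$. The discriminant is
$$z^4t^3(t-1)^2\big((1+z)(t-1)^2-z(11z+12)(t-1)-z(z+4)^2\big).$$
The quadratic factor has discriminant $z(5z+4)^3$ and takes the value $(1-z)^3$ at $t=0$. We get fibres $I_5,I_3,I_2$ at $t=\infty,0,1$, each with $k=1$, and two fibres $I_1$. Since $\alpha-1=z/(t-1)$ and $\beta(\alpha-1)=(t-1)/t$, the pointed cubic determines $(t,z)$. This gives (c). Replacing $P$ by $2P$ gives $[532]'$.

For $[54]$ take $(a_1,a_2,a_3)=(t+z,\ t,\ t^2)$. The discriminant is
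$$t^5\big((1-z)t^3-(3z^2-20z+16)t^2-z^2(3z+8)t-z^4\big).$$
The cubic factor has three distinct zeros in $\mathbf P^1$ for $z=1$, hence for general $z$. We get $I_5$ at $0$ with $k=2$, $I_4$ at $\infty$ with $k=1$, and three fibres $I_1$. Here $\beta=t$ and $\alpha=1+z/t$, which gives (c).

For $[4322]$ put $x_\pm=1+(z\pm1)t$ and take
$$y^2=x\big(x^2+(t^2-2zt-2)x+x_+x_-\big),\qquad P=(x_+,tx_+),\quad T=(0,0).$$
The discriminant is $16x_+^2x_-^2t^3(t-4z)$, and $t^2-2zt-2$ does not vanish at any singular fibre. We get $I_4,I_3,I_2,I_2$ at $t=\infty$, $t=0$, $x_+=0$ and $x_-=0$, with components as in table 1. Over $t=4z$ the cubic is $y^2=x(x-e)^2$ with $e=1-4z^2$. The invariant $x(P)/e=(1+2z)/(1-2z)$ is not constant.

For $[4]$ and $[222]$ let $p=t^2$ and $p=t^3-t$ respectively. Take
$$y^2=x^3+ax^2+pb\,x+(pc)^2,\qquad P=(0,pc),$$
with $a,b,c$ general of degrees $2$, $4-\deg p$ and $3-\deg p$. The discriminant is $16p^2$ times a polynomial congruent to $a^2(b^2-4ac^2)$ modulo $p$. This gives the required fibres and components at the zeros of $p$.

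At every other point of $\mathbf P^1$ the values of $a$, $pb$ and $pc$ can be prescribed freely, and the discriminant is a reduced polynomial in these values. By Bertini's theorem the remaining singular fibres have type $I_1$. The same freedom lets us deform one of them, with its point $P$, to any nearby pointed nodal cubic. This gives (c). $\square$

## 4. Abelian surfaces attached to two points of an elliptic curve

Let $P,P'$ be points of an elliptic curve $E$. Remove the zero section from the line bundle $\mathcal O_E(P'-O)$, normalized at $O$. What remains is a commutative group $G$, an extension of $E$ by $\mathbf C^*$. Its fibre over $P$ consists of the non-zero vectors of the line
$$M=\mathcal O_E(P'-O)|_P\otimes\mathcal O_E(O-P')|_O.\tag{3}$$
For such a vector $g$ we consider $A=G/g^{\mathbf Z}$.

Write $E=\mathbf C^*/q^{\mathbf Z}$ with $|q|<1$, and let $w,w'\in\mathbf C^*$ represent $P,P'$. Put
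$$\theta(x)=(1-x)\prod_{j\geq1}(1-q^jx)(1-q^j/x),\qquad F(x)=\theta(x/w')/\theta(x).$$
Then $F(qx)=w'F(x)$, and $F$ has divisor $P'-O$. Hence $G=(\mathbf C^*)^2/\langle(q,w')\rangle$. Writing $g=(w,r)$, we obtain
$$A=(\mathbf C^*)^2/\langle(q,w'),(w,r)\rangle.\tag{4}$$
There is a unique continuous homomorphism $\|\cdot\|:G\to\mathbf R_{>0}$ extending the absolute value on $\mathbf C^*$. It is given by
$$\log\|g\|=\log|r|-\frac{\log|w|\,\log|w'|}{\log|q|}.\tag{5}$$

**Lemma 4.1.** *Suppose that $P'=mP+T$ with $T$ of exact order $f$, and that $\|g\|<1$. Then $A$ is an abelian surface with a polarization of type $(1,mf^2)$. The same holds if $P$ and $P'$ exchange roles in the construction.*

*Proof.* Taking logarithms, $A$ is the quotient of $\mathbf C^2$ by the unit vectors $e_1,e_2$ and the rows $\lambda_1,\lambda_2$ of
$$Z=\begin{pmatrix}\tau_1&\zeta'\\ \zeta&\tau_2\end{pmatrix}=\frac1{2\pi i}\begin{pmatrix}\log q&\log w'\\ \log w&\log r\end{pmatrix}.$$
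These four vectors span a lattice $\Lambda$, because
$$4\pi^2\det\operatorname{Im}Z=\log|q|\,\log\|g\|>0.\tag{6}$$
By assumption $f\zeta'=fm\zeta+a\tau_1+c$ for integers $a,c$ with $\gcd(a,c,f)=1$. Define an alternating form $H$ on $\Lambda$ by
$$H(e_1,e_2)=0,\qquad H(\lambda_2,\lambda_1)=c,\qquad \big(H(\lambda_i,e_j)\big)=\Phi:=\begin{pmatrix}mf&0\\-a&f\end{pmatrix}.$$
The first Riemann relation requires $H$ to vanish on the pair of vectors $\lambda_i-\sum_jZ_{ij}e_j\in\Lambda\otimes\mathbf C$. It reads $-c-mf\zeta-a\tau_1+f\zeta'=0$, so it holds.

The second relation requires the symmetric matrix $\Phi\operatorname{Im}Z^t$ to be positive definite. Its first entry is $mf\operatorname{Im}\tau_1>0$, and its determinant is positive by (6). Finally, $H$ is primitive and has Pfaffian $\pm mf^2$.

If $P$ and $P'$ are exchanged, $Z$ is replaced by $Z^t$. The same calculation applies with $\Phi$ replaced by $d\,\Phi^{-1}$ and $c$ by $-c$. $\square$

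We now carry this out in a family as in Proposition 3.1. Formula (3) defines a line bundle $M$ on $B\setminus\bigcup\Gamma_i$.

Near $\Gamma_i$, with local equation $t$, the fibration is a Tate curve. Dropping the index $i$, the functions $q,w,w'$ are units times $t^n,t^k,t^{k'}$, where $k,k'$ are integers representing the components met by $P,P'$. Put
$$\nu=(kk'+\delta)/n\in\mathbf Z .$$
Extend $M$ over $\Gamma_i$ by declaring $r=t^\nu$ to be a generator. This does not depend on the representatives $w,w'$. Indeed, replacing $w$ by $qw$ replaces $r$ by $w'r$ and $\nu$ by $\nu+k'$, and similarly for $w'$.

**Lemma 4.2.** *The norm of a local generator of $M$ is bounded near $\Gamma_i$. If* (N1) *holds, then $M$ has degree $-1$ on each curve $\mathbf P^1\times\{z\}$.*

*Proof.* By (5), the generator satisfies $\log\|g\|=(\delta/n)\log|t|+O(1)$, and $\delta\geq0$.

Let $S$ be the smooth elliptic surface over $\mathbf P^1\times\{z\}$. We compare $M$ with
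$$M_0=P^*\mathcal O_S(P'-O)\otimes O^*\mathcal O_S(O-P'),$$
which has degree $(P-O)\cdot(P'-O)$. Choose $0\le k,k'<n$.

Along the component $j$ of the singular fibre, $0\le j<n$, the function $x$ has order $j$. The product formula shows that $F$ has order $\min(0,j-k')$ there. So along the smooth part of this component, a local generator of $\mathcal O_S(P'-O)$ has second coordinate equal to a unit times $t^{\min(0,j-k')}$.

Taking $j=k$ and $j=0$, we see that $M_0$ is generated by
$$r=t^{\min(0,k-k')+k'}=t^{\min(k,k')}.$$
Together with (1) this gives
$$\deg M=\deg M_0-\sum_i\big(\nu_i-\min(k_i,k_i')\big)=-\langle P,P'\rangle-\sum_i\frac{\delta_i}{n_i}.$$
Since $\langle P,P'\rangle=m\,h(P)$, this equals $-1$. $\square$

Exchanging $P$ and $P'$ gives a second line bundle $M'$. Lemma 4.2 holds for it too, as the calculation is symmetric.

## 5. Gluing and smoothing

From now on fix $d\in\mathcal D$ and a family of the type given in table 2.

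Near $\Gamma_0$ choose $w$ and $w'$ to be units. Then $w'=\varepsilon w^m$ for a constant root of unity $\varepsilon$. By Proposition 3.1(c) we can choose $z_0\in\Delta$ at which $w|_{\Gamma_0}$ has non-zero derivative.

Let $C_1\subset M$ and $C_2\subset M'$ be the zero sections over $\mathbf P^1\times\{z_0\}$. By Lemma 4.2 they have neighbourhoods $V\subset M$ and $V'\subset M'$ on which $\|g\|<1/2$ wherever the norm is defined.

Since $n_0=1$, the functions $(q,w,r)$ are coordinates on $V$ near the point $o$ of $C_1$ over $\Gamma_0$. The abelian surfaces there are given by (4). Similarly $V'$ has coordinates $(q',w,r')$, and its abelian surfaces are
$$(\mathbf C^*)^2/\langle(q',w),(w',r')\rangle .$$
We identify the two charts by
$$q'=r,\qquad r'=q .$$
Exchanging the two factors of $(\mathbf C^*)^2$ then identifies the two families.

This gluing can be made Hausdorff. Take a small polydisc $U$ around $o$ whose closure lies in both charts. The curves $C_1\subset\{r=0\}$ and $C_2\subset\{q=0\}$ meet only at $o$, so they cut out disjoint compact subsets of $\partial U$. Shrink $V$ and $V'$ so that no point of $\partial U$ lies in both, and glue along $V\cap U\cap V'$. The graph of the gluing is then closed.

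We obtain a complex 3-fold $W$, which we may take connected, containing the nodal curve $C_0=C_1\cup C_2$. It carries the following smooth divisors:

- $D_1$, which is the zero section in $V$ and the preimage of $\Gamma_0$ in $V'$;
- $D_2$, which is the zero section in $V'$ and the preimage of $\Gamma_0$ in $V$;
- $\Theta_1,\dots,\Theta_{2s}$, the preimages of $\Gamma_1,\dots,\Gamma_s$ in $V$ and in $V'$.

Over the complement $W^\circ$ of these divisors we have a holomorphic family of abelian surfaces with a zero section.

**Lemma 5.1.** *The forms $H$ of Lemma 4.1 define a polarization of type $(1,d)$ on this family. The classifying map $W^\circ\to\mathcal A_d$ is open on the part of $W^\circ$ near $o$.*

*Proof.* Near $o$ the periods $\tau_1,\zeta,\tau_2$ are local coordinates on $W^\circ$. So the period map is a local isomorphism onto an open subset of the Siegel space. Since $W^\circ$ is connected, its very general fibre has Picard number one. Such a fibre has only one primitive polarization. Hence the locally defined forms $H$ agree on overlaps. $\square$

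**Proposition 5.2.** *The curve $C_0$ moves in $W$ in a smooth two-dimensional family, whose general member $C$ is a smooth rational curve. This curve is disjoint from $D_1\cup D_2$ and meets each $\Theta_j$ transversally in one point. The abelian surfaces over the curves $C$ cover a non-empty Euclidean open subset of $\mathcal A_d$.*

*Proof.* The curve $C_1$ has trivial normal bundle in $D_1$, and $D_1\cdot C_1=\deg M=-1$. So there is an exact sequence
$$0\to\mathcal O\to N_{C_1/W}\to\mathcal O(-1)\to0 .$$
The bundle $N_{C_0/W}|_{C_1}$ is obtained from $N_{C_1/W}$ by allowing a simple pole at $o$ in the direction of $C_2$ [GHS, Lemma 2.6]. This direction is transverse to $D_1$. Therefore $N_{C_0/W}|_{C_1}$ is an extension of $\mathcal O$ by $\mathcal O$, hence trivial. The same holds on $C_2$, so
$$N_{C_0/W}\cong\mathcal O_{C_0}^{\oplus2}.$$

In particular $h^0(N_{C_0/W})=2$ and $h^1(N_{C_0/W})=0$. So the Douady space of $W$ is smooth of dimension 2 at $C_0$. The normal bundle is globally generated and surjects onto the space $T^1$ of the node. Hence the general deformation $C$ is smooth.

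Global generation also shows that the deformations cover a neighbourhood of any smooth point of $C_0$. The singular members sweep out at most a surface. Taking the point near $o$ and applying Lemma 5.1 gives the last assertion.

Finally, $D_i\cdot C=D_i\cdot C_0=-1+1=0$. The curve $C$ is irreducible, and it is not contained in $D_i$ because it is close to $C_0$. So it is disjoint from $D_i$. The statement on $\Theta_j$ holds for $C_0$ and is preserved under small deformations. $\square$

## 6. Singular fibres

Fix a curve $C$ as in Proposition 5.2, and put $C^\circ=C\cap W^\circ$. Let $X^\circ\to C^\circ$ be the family of abelian surfaces. Let $\mathcal L$ be the symmetric line bundle on $X^\circ$ with Riemann form $2H$ and trivial semicharacter, rigidified along the zero section.

Let $t$ be a coordinate at one of the $2s$ points of $C\setminus C^\circ$. Since $C$ avoids $D_1\cup D_2$, the family near this point is $(\mathbf C^*)^2/Y$. Here $Y\cong\mathbf Z^2$ is generated by the rows of a matrix $(u_{ij}t^{N_{ij}})$, and the $u_{ij}$ are units. At a point of $V$ we have
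$$N=\begin{pmatrix}n&k'\\k&\nu\end{pmatrix},\qquad \det N=\delta .$$

Put $\Lambda_0=\mathbf Ze_1\oplus\mathbf Ze_2$. We regard $N$ as a map $Y\to\Lambda_0$, and the matrix $\Phi$ of Lemma 4.1 as a pairing $Y\times\Lambda_0\to\mathbf Z$. At a point of $V'$ the pair $(N,\Phi)$ is replaced by $(N^t,d\,\Phi^{-1})$.

**Lemma 6.1.** *If $\delta>0$, there are no bases of $Y$ and $\Lambda_0$ in which $N$ and $\Phi$ are both diagonal.*

*Proof.* Passing to dual bases shows that the statements for $(N,\Phi)$ and for $(N^t,d\,\Phi^{-1})$ are equivalent. So consider a point of $V$. It suffices to show that the form $\delta N^{-1}\Phi$ on $\Lambda_0$ cannot be diagonalized over $\mathbf Z$.

Since $fk'=fmk+an$, we have
$$\delta N^{-1}\Phi=\begin{pmatrix}mf\nu+ak'&-fk'\\-fk'&fn\end{pmatrix},$$
with determinant $d\delta$. As $0<\delta<n$ and $\delta\equiv-kk'\pmod n$, the integer $n$ does not divide $k'$. So the form is equivalent to one with matrix
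$$\begin{pmatrix}l&b\\b&fn\end{pmatrix},\qquad 0<b\le fn/2.$$
By (N2) we have $d\delta>(fn)^2/4\ge b(fn-b)$. Hence $l=(d\delta+b^2)/(fn)>b$. The form is therefore
$$(l-b)\,v_1^2+(fn-b)\,v_2^2+b\,(v_1+v_2)^2,$$
with three positive coefficients. The Delaunay cells of such a form are triangles, whereas those of a diagonal form are rectangles. $\square$

For $y\in Y$ let $\chi_y$ be the character of $(\mathbf C^*)^2$ given by $\Phi(y,\cdot)$. The first Riemann relation gives $\chi_y(y')=\chi_{y'}(y)$. Taking orders in $t$ shows that $\Phi N^t$ is symmetric. It is positive semidefinite by the second relation, and it has the same rank as $N$.

So on $R=N(Y)\otimes\mathbf R$ there is a positive definite quadratic form $Q$ with
$$Q(v+Ny)-Q(v)=2\Phi(y,v)+\Phi(y,Ny).\tag{7}$$
The space $R$ is a plane if $\delta>0$ and a line if $\delta=0$.

**Lemma 6.2.** *There are an $N(Y)$-periodic triangulation of $R$ with vertex set $R\cap\Lambda_0$ and a function $\psi$ on $R$ with the following properties. It is affine on each simplex, rational at the vertices and strictly convex across each wall, and it satisfies* (7) *in place of $Q$.*

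*Proof.* If $R$ is a line, or if the Delaunay cells of $Q$ are triangles, interpolate the values of $Q$ at the lattice points.

Otherwise $Q$ is diagonal in some basis $v_1,v_2$ of $\Lambda_0$, and the cells are the unit squares. Suppose that $v_1\in N(Y)$. Then $N(Y)=\mathbf Zv_1\oplus\mathbf Z\delta v_2$, so $N$ and $\Phi$ can be diagonalized together. This contradicts Lemma 6.1. Thus $v_1\notin N(Y)$, and likewise $v_2\notin N(Y)$.

It follows that a general $N(Y)$-periodic function $\eta:\Lambda_0\to\mathbf Q$ satisfies
$$\eta(v)+\eta(v+v_1+v_2)\ne\eta(v+v_1)+\eta(v+v_2)\qquad\text{for all }v\in\Lambda_0 .$$
For small rational $\epsilon>0$, the convex interpolation of $Q+\epsilon\eta$ divides every square into two triangles. $\square$

**Proposition 6.3.** *The family extends over $t=0$ to a proper family with smooth total space and reduced normal crossing fibre, such that:*

(a) *the zero section extends, and $dt\wedge d\log x_1\wedge d\log x_2$ generates the canonical bundle;*

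(b) *a positive power of $\mathcal L$ extends to a relatively ample line bundle;*

(c) *if $\delta>0$, the fibre has $\delta$ components and Euler number $2\delta$; if $\delta=0$, it has $\gcd(N_{ij})$ components and Euler number $0$.*

*Proof.* Suppose first that $\delta=0$, and choose bases with $N=\operatorname{diag}(l,0)$, $l>0$. The second generator of $Y$ is then a pair of units $(u,u')$. Since $\|g\|<1/2$, formula (6) shows that $|\det\operatorname{Im}Z|$ tends to infinity as $t\to0$. Hence $|u'(0)|\neq1$. So this is a degeneration of torus rank one, with elliptic part $\mathbf C^*/u'(0)^{\mathbf Z}$. If $\delta>0$, the torus rank is two.

In both cases we apply Mumford's construction ([Mu]; for the analytic form see [HKW, Part II] and [EGS]). The cones over the simplices of Lemma 6.2, placed at height one in $(\Lambda_0\oplus\mathbf Z)\otimes\mathbf R$, define a toric 3-fold $\tilde X$ over the $t$-line. Over a small disc, $Y$ acts freely and properly discontinuously on $\tilde X$, and the quotient is proper.

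Every lattice point of $R$ is a vertex, so the cones are unimodular and $\tilde X$ is smooth. The function $t$ vanishes to order one on each toric divisor. This gives the statement on the canonical bundle. The zero section extends through the component of the vertex $0$.

The components of the fibre correspond to the vertices modulo $N(Y)$. Its Euler number is the number of triangles modulo $N(Y)$. This proves (c).

For (b), consider the cocycle
$$j(y,x)=\chi_y(y)\,\chi_y(x)^2 .$$
Over the punctured disc it defines a symmetric rigidified line bundle with Riemann form $\pm2H$. The square of this bundle is therefore $\mathcal L^{\pm2}$.

The order of $j(y,\cdot)$ along the toric divisor of a vertex $v$ is the right hand side of (7). So a suitable multiple of $\psi$ defines a toric line bundle on $\tilde X$ on which the corresponding power of the cocycle acts. This bundle descends to the quotient. By strict convexity, either it or its inverse has positive degree on every compact toric curve. Call that one $\mathcal M$.

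If $\delta>0$, the normalized components of the fibre are complete toric surfaces, so $\mathcal M$ is ample on them.

If $\delta=0$, the normalized components are ruled surfaces $\mathbf P(\mathcal O\oplus L_0)$ over an elliptic curve, with $\deg L_0=0$. They are glued in a cycle along the two natural sections. The bundle $\mathcal M$ has degrees $\alpha_j>0$ on the rulings, and the same degree $\beta$ on all double curves. Its self-intersection on the fibre is $2\beta\sum\alpha_j$. This equals the self-intersection on a smooth fibre, which is positive. So $\beta>0$, and $\mathcal M$ is ample on each component.

In both cases $\mathcal M$ is ample on the central fibre, hence relatively ample near it. In particular $\mathcal M^2$ extends a positive power of $\mathcal L$. $\square$

## 7. Calabi-Yau 3-folds and their invariants

Filling in all $2s$ fibres gives a compact complex 3-fold with a fibration $\pi:X\to C\cong\mathbf P^1$ and a section.

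**Proposition 7.1.** *$X$ is projective and $K_X\cong\mathcal O_X$.*

*Proof.* By Proposition 6.3(b), a power of $\mathcal L$ extends to a $\pi$-ample line bundle on $X$. So $X$ is projective.

Let $L$ be the Hodge bundle of the elliptic fibration over $B$. It has degree 1 on $\mathbf P^1\times\{z_0\}$, because the elliptic surface is rational. Near each $\Gamma_i$ it is generated by the form $d\log x_1$ on the Tate curve.

The extension $0\to\mathbf C^*\to G\to E\to0$ identifies the invariant 2-forms on $A$ with $L$. Under this identification $d\log x_1\wedge d\log x_2$ corresponds to $d\log x_1$. The gluing of section 5 changes only the sign of this 2-form. So the pullbacks of $L$ to $V$ and $V'$ glue to a line bundle $\Omega$ on $W$, and
$$\Omega\cdot C=\Omega\cdot C_1+\Omega\cdot C_2=2 .$$
By Proposition 6.3(a) we have $K_X\cong\pi^*(K_C\otimes\Omega|_C)$, which is trivial. $\square$

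**Proposition 7.2.** *$X$ is simply connected. In particular it is a Calabi-Yau 3-fold.*

*Proof.* The group $\pi_1(X^\circ)=\Lambda\rtimes\pi_1(C^\circ)$ surjects onto $\pi_1(X)$. The factor $\pi_1(C^\circ)$ maps trivially, because the section extends over $C$. So $\pi_1(X)$ is a quotient of $\Lambda/K$, where $K$ is generated by the elements $\gamma\lambda-\lambda$ with $\gamma\in\pi_1(C^\circ)$ and $\lambda\in\Lambda$. We show that $K=\Lambda$.

The curve $C$ consists of a disc in $V$ and a disc in $V'$, which overlap in an annulus near $o$. Take the base point in this annulus, and use the basis $e_1,e_2,\lambda_1,\lambda_2$ given by (4). Along the core of the annulus, $q$ and $r$ wind once around the origin in opposite directions. The monodromy is therefore
$$\lambda_1\mapsto\lambda_1+e_1,\qquad\lambda_2\mapsto\lambda_2-e_2 .$$
Thus $e_1,e_2\in K$.

Over the first disc, $H_1(G)=\langle e_1,e_2,\lambda_1\rangle$ is a local subsystem of $\Lambda$. Its quotient by $\mathbf Ze_2$ is $H_1(E)$, with the monodromy of the elliptic surface $S$. The intersection form identifies the coinvariants of $H_1(E)$ with the dual of the group of torsion sections of $S$. If $d\neq36$, this group is trivial by Lemma 2.2. Hence $H_1(G)\subset K$.

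If $d=36$, the coinvariants form a group of order 2, detected by the pairing with $T$. The vanishing cycle $v$ of the fibre $I_4$ pairs non-trivially with $T$, because $T$ meets component 2. The local monodromy at this fibre moves the period of $g$ by an element of $H_1(G)$ whose image in $H_1(E)$ is $kv$. Since $k$ is odd, we again get $H_1(G)\subset K$.

The same argument applies over the second disc; for $d=36$ it uses that $k'$ is odd at the fibre $I_4$. It gives $\langle e_1,e_2,\lambda_2\rangle\subset K$. Hence $K=\Lambda$. $\square$

**Proposition 7.3.** *Let $d\geq4$ and let $C$ be very general. Then $\pi$ has eight singular fibres, and*
$$h^{1,1}(X)=2+2\sum_{i=1}^4\delta_i,\qquad h^{2,1}(X)=2 .$$

*Proof.* Here $s=4$, and each $\delta_i$ occurs at two of the eight singular fibres. We use the Leray spectral sequence, which degenerates over a curve, and the local invariant cycle theorem [Zu, §15]. There are three contributions to $b_2(X)$.

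First, $h^2(C,\mathbf Q)=1$.

Second, $R^1\pi_*\mathbf Q$ is the direct image of its restriction to $C^\circ$. That local system has no invariants or coinvariants, by the proof of Proposition 7.2. The Euler characteristic gives
$$h^1(R^1\pi_*\mathbf Q)=\sum\operatorname{rank}N-8.$$
This is the number of fibres with $\delta>0$.

Third, $h^0(R^2\pi_*\mathbf Q)$ is the dimension of the invariants in $H^2(A,\mathbf Q)$, plus $c-1$ for each fibre with $c$ components. The invariants come from $H^2(X)$, so they have type $(1,1)$. Since $C$ is very general, they are spanned by $H$. A fibre with $\delta>0$ contributes $\delta-1$. A fibre with $\delta=0$ is irreducible, because $\gcd(n,k,k')=1$ in types $[532]$, $[54]$ and $[4322]$.

Adding up gives $h^{1,1}=b_2=2+2\sum\delta_i$. By Proposition 6.3(c), the Euler number $2(h^{1,1}-h^{2,1})$ equals $4\sum\delta_i$. Hence $h^{2,1}=2$. $\square$

For $d=20$ we obtain $h^{1,1}=h^{2,1}=2$. These are also the Hodge numbers of the resolved quintics with a pencil of $(1,20)$-polarized surfaces in [GP3].

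## 8. Conclusion

For completeness we include the known argument for the converse direction (cf. [HR, §1]).

**Lemma 8.1.** *Let $A$ be a $(1,d)$-polarized abelian surface with $\operatorname{End}A=\mathbf Z$, contained in a Calabi-Yau 3-fold $X$. Then there is a non-constant rational map from $\mathbf P^1$ to $\mathcal A_d$ whose image contains $[A]$.*

*Proof.* By adjunction $\mathcal O_A(A)$ is trivial. Since $h^1(\mathcal O_X)=0$, the system $|A|$ is a pencil without base points. An ample class on $X$ restricts to a multiple of the polarization of $A$. So the smooth members of the pencil define a map from an open subset of $\mathbf P^1$ to $\mathcal A_d$.

Suppose that this map is constant. Then the monodromy lies in $\operatorname{Aut}(A,0)=\{\pm1\}$, so it acts trivially on $H^2(A,\mathbf Q)$. By the global invariant cycle theorem, $H^2(X,\mathbf Q)\to H^2(A,\mathbf Q)$ is surjective. This is impossible, because $h^2(\mathcal O_X)=h^1(\mathcal O_X)=0$. $\square$

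**Theorem 8.2.** *For a positive integer $d$ the following are equivalent.*

(i) *The very general $(1,d)$-polarized abelian surface is contained in a Calabi-Yau 3-fold.*

(ii) *Every abelian surface in a dense Zariski open subset of $\mathcal A_d$ is a fibre of a fibration $X\to\mathbf P^1$ with a section, where $X$ is a simply connected Calabi-Yau 3-fold.*

(iii) *$\mathcal A_d$ is uniruled.*

(iv) *$d\le12$ or $d\in\{14,15,16,18,20,24,30,36\}$.*

*For $d\ge4$ in this list, $X$ may be chosen with exactly eight singular fibres, with $h^{2,1}(X)=2$, and with $h^{1,1}(X)$ as in table 2.*

*Proof.* Clearly (ii) implies (i). By Lemma 8.1, (i) gives a rational curve through the very general point of $\mathcal A_d$, which implies (iii). A uniruled variety has geometric genus zero, so (iii) implies (iv) by Gritsenko's theorem.

Assume (iv). Consider simply connected Calabi-Yau 3-folds in projective space, each with a fibration over $\mathbf P^1$, a section and a marked smooth fibre. Require the marked fibre to be an abelian surface on which the hyperplane class is a multiple of a polarization of type $(1,d)$. For $d\geq4$ also prescribe the number of singular fibres and the Hodge numbers.

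By the theory of Hilbert schemes, these data are parametrized by countably many quasi-projective varieties. Each has a constructible image in $\mathcal A_d$. By Propositions 5.2 and 7.1–7.3, the union of the images contains the very general point of a non-empty Euclidean open set. By Baire's theorem one of the images is Zariski dense. Being constructible, it contains a dense Zariski open subset. This proves (ii) and the last assertion. $\square$
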